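\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\wh}{\widehat}
\newcommand{\til}{\widetilde}
\newcommand{\m}{\mathfrak m}
\newcommand{\mc}{\mathcal}
\newcommand{\mbb}{\mathbb}

\title{Wild Brauer classes and field invariants\\ of two-dimensional complete domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

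\begin{abstract}
We find the optimal period-index bound, in terms of the residue field, for fraction fields of two-dimensional complete domains and for function fields of curves over complete discretely valued fields. There is no restriction on the period or on the characteristic. In particular, period equals index when the residue field is algebraically closed. The method also proves the case $p=2$ of a conjecture of Bhaskhar and Haase on Brauer groups, and a conjecture of Parimala and Suresh on the $u$-invariant.
\end{abstract}

\section{Introduction}

In this paper we study central simple algebras and quadratic forms over fields that are two-dimensional over a residue field $k$, with emphasis on the prime $p=\cha(k)$. Away from $p$, the period-index bound for such a field is known to be governed by curves over $k$. We show that this remains true at $p$, and we find the best exponent at every prime.

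Let $T$ be a complete discrete valuation ring with uniformizer $t$ and fraction field $K$. Throughout, $E$ is a field of one of three types:
\begin{enumerate}[\ \ (i)]
\item the fraction field of a Noetherian complete local domain $R$ of dimension two;
\item a finite separable extension of the fraction field of $\wh{T[x]}$, the $t$-adic completion of $T[x]$;
\item a one-variable function field over $K$.
\end{enumerate}
We write $k$ for the residue field of $R$ or $T$. If $p=\cha(k)>0$, then $n$ denotes the $p$-rank of $k$, so that $[k:k^p]=p^n$. For a prime $\ell$, define $b_\ell(k)\le\infty$ by
\[
\ell^{\,b_\ell(k)}=\sup\ [M':M]\cdot\ind(\beta_{M'}).
\]
Here $M$ runs over the one-variable function fields over $k$, $\beta$ over the $\ell$-torsion classes in $\Br(M)$, and $M'/M$ over the cyclic extensions of degree $1$ or $\ell$.

\begin{thm}\label{main}
Let $\ell$ be any prime, possibly equal to $p$, and let $b=b_\ell(k)$.
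\begin{enumerate}[(a)]
\item If $b<\infty$ and $\alpha\in\Br(E)$ has $\ell$-power period, then $\ind(\alpha)$ divides $\per(\alpha)^{b}$.
\item The exponent is optimal for every $k$ and $\ell$. Namely, let $E$ be the fraction field of a regular ring $R$, of $\wh{T[x]}$, or of $T[x]$. Then the supremum of the indices of classes of period $\ell$ over finite separable extensions of $E$ is $\ell^b$.
\end{enumerate}
\end{thm}

\begin{cor}\label{main cor}
Let $\alpha\in\Br(E)$.
\begin{enumerate}[(a)]
\item If $\ind(\beta)$ divides $\per(\beta)^d$ for all Brauer classes $\beta$ over one-variable function fields over $k$, then $\ind(\alpha)$ divides $\per(\alpha)^{d+1}$.
\item If $k$ is algebraically closed, then $\ind(\alpha)=\per(\alpha)$.
\item If $\per(\alpha)$ is a power of $p$ and $n<\infty$, then $\ind(\alpha)$ divides $\per(\alpha)^{n+2}$.
\end{enumerate}
\end{cor}

For example, period equals index over all finite extensions of $\overline{\mbb F}_p((x,y))$, of the fraction field of $W(\overline{\mbb F}_p)[[x]]$, and of $\wh{\mbb Q_p^{\mathrm{ur}}}(x)$. One step in the proof concerns discretely valued fields and is of separate interest.

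\begin{thm}\label{intro dvf}
Let $L$ be a henselian discretely valued field whose residue field has characteristic $p$ and finite $p$-rank $r$. A class of period $p$ in $\Br(L)$ is split by an unramified extension or has index dividing $p^r$. In either case its index divides $p^{r+1}$.
\end{thm}

For quadratic forms, let $\hat u(M)$ be the supremum of the dimensions of anisotropic forms over a field $M$, with singular forms allowed. This is $u(M)$ if $\cha(M)\ne2$.

\begin{thm}\label{main qf}
Suppose that $\cha(E)=0$ and $\cha(k)=2$. Then $u(E)\le\sup\hat u(M)$, where $M$ runs over the finitely generated extensions of $k$ of transcendence degree two. In particular $u(E)\le 8[k:k^2]$, and $u(E)\le 2^{i+2}$ if $k$ is a $C_i$ field.
\end{thm}

For periods prime to $p$, the exponent $d+1$ was obtained by Harbater, Hartmann and Krashen \cite[Theorem~1.1]{HHK15} in cases (i) and (ii), and in \cite{HHK09} and \cite{Lie} in case (iii), following \cite{Sal97}. See \cite{FS} and \cite{COP} for the strictly henselian case. For $p$-power periods in mixed characteristic, the exponent $2n+2$ appears in \cite{PS14} and \cite[Theorem~4.23]{HHK15}. The best previous bound is due to Srimathy \cite{Sri}. It is $n+2$ in case (iii), for $p$ odd, or for $p=2$ under a vanishing hypothesis on the Brauer group of the residue field. We will see that $b_p(k)$ is $n+1$ or $n+2$, and that the smaller value occurs for many natural fields (Example~\ref{examples}). Corollary~\ref{main cor}(b) was known in case (iii) for $2$- and $3$-primary classes, by Artin's theorem on $C_2$ fields \cite{Art}. Zhao \cite{Zha} proved it for $p$-torsion classes of Swan conductor less than $p$ on curves with good reduction over $k((t))$.

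The exponent $r+1$ in Theorem~\ref{intro dvf} was conjectured by Bhaskhar and Haase \cite{BH}, who proved it for $r\le3$. It was proved for odd $p$ in \cite{Sri}; see also \cite{Dut}, and \cite{Chi} for lower bounds. For $r=1$ the dichotomy goes back to Kato \cite{Kat79}; see \cite{Zha}. The bound $8[k:k^2]$ in case (iii) was conjectured by Parimala and Suresh \cite{PS14}, who proved it for perfect $k$ and later showed that $u(E)$ is finite when $n$ is \cite{PS15}.

The main new ingredient is an inequality for division algebras whose residue algebra has inseparable center (Proposition~\ref{dichotomy}). It comes from comparing the algebra with a generic unramified one, and it works uniformly in $p$. Patching reduces our problems to valuations, but these need not be discrete. We treat the non-discrete ones by passing to an ultrapower, transferring to characteristic $p$, and simplifying a differential form by blowing up.

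Section~\ref{henselian} contains the abstract results on henselian fields. Section~\ref{valuations} treats valuations on two-dimensional local rings. In Section~\ref{applications} we prove a local-global principle and apply it to quadratic forms and central simple algebras.

\section{Division algebras over henselian fields}\label{henselian}

This section proves Theorem~\ref{intro dvf} and an analog for dense value groups. We first collect standard facts and some properties of $b_\ell(k)$.

\subsection{Setup}

We write ${}_\ell\!\Br$ for $\ell$-torsion. A character $\chi\in H^1(\kappa,\mbb Z/\ell)$ defines a cyclic extension $\kappa_\chi$ and cyclic algebras $(\chi,c)$. In characteristic $p$, the symbol $[a,c)$ denotes the algebra with generators $\theta,y$ and relations $\theta^p-\theta=a$, $y^p=c$, $y\theta=(\theta+1)y$. These symbols generate ${}_p\!\Br$.

\begin{enumerate}[(B1)]
\item If $\kappa$ has characteristic $p$, Frobenius acts on $\Br(\kappa)$ as multiplication by $p$. So $\kappa^{1/p}$ splits ${}_p\!\Br(\kappa)$, and if $\kappa$ has $p$-rank $m$ then $\ind(\tau)\mid p^m\ind(p\tau)$ for all $\tau\in\Br(\kappa)$.
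\item Restriction to a finite purely inseparable extension is surjective on Brauer groups \cite[Theorem~4.1.5]{Jac}.
\item Over any field, if $\ind(\beta)\mid p^s$ with $s\ge1$, then $\ind(p\beta)\mid p^{s-1}$ \cite[Chapter~V]{Alb}.
\end{enumerate}

Now let $L$ be a henselian valued field with residue field $\kappa$, and let $D$ be a central division $L$-algebra. For the following, see \cite{JW}, especially Proposition~1.7 and Theorems~2.8 and~5.15.

\begin{enumerate}[(H1)]
\item The valuation extends uniquely to $D$, with residue division algebra $\bar D$ and value group $\Gamma_D$. We have $[\bar D:\kappa][\Gamma_D:\Gamma_L]\le[D:L]$, with equality if $L$ is complete and discretely valued. The center of $\bar D$ is normal over $\kappa$, and each of its $\kappa$-automorphisms is induced by conjugation by an element of $D^\times$.
\item Unramified lifting $\beta\mapsto\til\beta$ is an injective, index-preserving homomorphism $\Br(\kappa)\to\Br(L)$.
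\item If $L$ has rank one, then $D\otimes_L\wh L$ is a division algebra, namely the completion of $D$.
\item Let $L$ be discretely valued with uniformizer $\pi$. Call a class in ${}_\ell\!\Br(L)$ \emph{tame} if it is split by an unramified extension. This is automatic if $\ell\ne\cha(\kappa)$. The tame classes are those of the form $\til\beta+(\chi,\pi)$, with $\beta\in{}_\ell\!\Br(\kappa)$ and $\chi\in H^1(\kappa,\mbb Z/\ell)$. Such a class has index $[\kappa_\chi:\kappa]\ind(\beta_{\kappa_\chi})$.
\end{enumerate}

Note that $b_\ell(k')\le b_\ell(k)$ if $k'/k$ is finite. A bound involving $b_\ell(k)$ is understood to be vacuous when $b_\ell(k)=\infty$.

\begin{lem}\label{b lemma}
Let $\kappa$ be algebraic over $k$, let $\beta\in{}_\ell\!\Br(\kappa)$, and let $b=b_\ell(k)$.
\begin{enumerate}[(a)]
\item If $\kappa_1,\kappa_2$ are cyclic over $\kappa$ of degree $1$ or $\ell$, then $[\kappa_1\kappa_2:\kappa]\ind(\beta_{\kappa_1\kappa_2})$ divides $\ell^b$.
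\item If $\kappa$ contains a primitive $\ell$-th root of unity, then $\ell\cdot\ind(\beta)$ divides $\ell^b$.
\item If $p>0$, then $n+1\le b_p(k)\le n+2$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) and (b) the data descend to a finite extension of $k$, so we may assume that $\kappa/k$ is finite. Let $M=\kappa(z)$. For (a), write $\kappa_1=\kappa_\chi$ and take the class $\beta+(\chi,z)$ and $M'=\kappa_2(z)$. By (H4), the index over $\kappa_2((z))$ is $[\kappa_1\kappa_2:\kappa_2]\ind(\beta_{\kappa_1\kappa_2})$, and this divides the index over $M'$. For (b), take the class $\beta$ and $M'=\kappa(z^{1/\ell})$.

The upper bound in (c) follows from (B1), since one-variable function fields over $k$ have $p$-rank $n+1$. For the lower bound, let $u_1,\dots,u_r\in k$ be $p$-independent. Let $k'$ be obtained from $k$ by adjoining $\mbb F_q$, where $q=p^{r+1}$. Let $h_0,\dots,h_r$ be an $\mbb F_p$-basis of $\mbb F_q$, with dual basis $\chi_0,\dots,\chi_r$. The group $\mbb F_q$ acts on $k'(\theta)$ by translations. Let $M$ be its fixed field, and $M'$ the fixed field of $\langle h_1,\dots,h_r\rangle$.

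The algebra $\bigotimes_{i=1}^r(\chi_i,u_i)$ over $M'$ is generated by $k'(\theta)$ and commuting elements $y_i$, with $y_i^p=u_i$ and $y_i\theta=(\theta+h_i)y_i$. So it is a central localization of a differential polynomial ring $Z[\theta;\partial]$ over the field $Z=k'(y_1,\dots,y_r)$. That ring is a domain, so the index is $p^r$. Hence $b_p(k)\ge r+1$.
\end{proof}

\subsection{A dichotomy}

The next lemma produces a class over $\kappa$ whose index drops as much as possible over a given inseparable extension. Doing so requires enlarging $\kappa$, and it is essential that the $p$-rank does not grow.

\begin{lem}\label{generic lift}
Let $Z/\kappa$ be purely inseparable of degree $p^N$, and let $\delta\in\Br(Z)$. Put
\[
\kappa'=\kappa(t_1^{1/p^\infty},\dots,t_N^{1/p^\infty}),\qquad Z'=Z\otimes_\kappa\kappa',
\]
where the $t_i$ are indeterminates. Then there is a class $\tau\in\Br(\kappa')$ with $\tau_{Z'}=\delta_{Z'}$ and $\ind(\tau)=p^N\ind(\delta)$.
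\end{lem}

\begin{proof}
Descending a tower of extensions of degree $p$, we reduce to the case $N=1$. Write $Z=\kappa(y)$ with $y^p=c$, and let $\Delta$ be the division algebra of class $\delta$. By (B2) there is a central simple $\kappa$-algebra $C$ with $C\otimes Z\cong M_h(\Delta)$.

The algebra $C\otimes[t_1,c)$ over $\kappa(t_1)$ is a central localization of $(C\otimes Z)[\theta;1\otimes\partial]$, where $\partial y=-y$. Any derivation of $M_h(\Delta)$ is the sum of an inner derivation and one acting entrywise by a derivation $\partial'$ of $\Delta$. So this ring is isomorphic to $M_h(\Delta[\theta';\partial'])$. As $\Delta[\theta';\partial']$ is a domain, $C\otimes[t_1,c)$ has index $p\deg(C)/h=p\ind(\delta)$.

Over $\kappa(t_1^{1/p^j})$ we have $[t_1,c)\cong[t_1^{1/p^j},c)$, so the index is the same there, and hence also over $\kappa'$. Since $Z'$ splits $[t_1,c)$, the class of $C\otimes[t_1,c)$ is as required.
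\end{proof}

\begin{prop}\label{dichotomy}
Let $L$ be a henselian valued field whose residue field $\kappa$ has characteristic $p$ and finite $p$-rank $m$. Let $D$ be a central division $L$-algebra of period $p$ with $[\bar D:\kappa]=[D:L]$. Then either $\bar D$ is central over $\kappa$ and $D$ is its unramified lift, or $\deg(D)$ divides $p^{m-1}$.
\end{prop}

\begin{proof}
Lifts of a basis of $\bar D$ form a basis of the valuation ring $O_D$ over $O_L$, and $\Gamma_D=\Gamma_L$. So each element of $D^\times$ is a unit times an element of $L^\times$. By (H1), the center $Z$ of $\bar D$ is purely inseparable over $\kappa$. If $Z=\kappa$, then $O_D$ is an Azumaya algebra and we are in the first case.

Suppose that $Z\ne\kappa$, and let $\delta=[\bar D]\in\Br(Z)$. Since $\deg(D)^2=[Z:\kappa]\ind(\delta)^2$, we have
\[
[Z:\kappa]=p^{2s},\qquad \deg(D)=p^s\ind(\delta)
\]
for some $s\ge1$. Take $\kappa'$, $Z'$ and $\tau$ as in Lemma~\ref{generic lift}. The field $\kappa'$ again has $p$-rank $m$. Let $L'$ be the henselization of $L(t_1^{1/p^\infty},\dots,t_{2s}^{1/p^\infty})$ at the Gauss valuation, so that $L'$ has residue field $\kappa'$. Let $\mc T$ be an Azumaya algebra over $O_{L'}$ lifting $\tau$.

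The $O_{L'}$-algebra $\Lambda=O_D\otimes_{O_L}\mc T^{\mathrm{op}}$ is finite and free. Its reduction is central simple over $Z'$ of class $\delta_{Z'}-\tau_{Z'}=0$, so is a matrix algebra over $Z'$. As $O_{L'}$ is henselian, a primitive idempotent of the reduction lifts to an idempotent $e\in\Lambda$. Then $e\Lambda e$ is free of rank $[Z':\kappa']=p^{2s}$. Thus
\[
\ind\bigl([D_{L'}]-\til\tau\bigr)\mid p^s .
\]
Now multiply this class by $p$. Since $p[D]=0$, facts (B3) and (H2) give $\ind(p\tau)\mid p^{s-1}$. By (B1),
\[
p^{2s}\ind(\delta)=\ind(\tau)\ \bigm|\ p^{m}\cdot p^{s-1}.
\]
Dividing by $p^s$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro dvf}]
By (H3) we may assume that $L$ is complete. Let $\kappa$ be its residue field, $\pi$ a uniformizer, and $D$ the division algebra of the class. Write $\Gamma_L=\mbb Z$ and $\Gamma_D=\frac1e\mbb Z$. For a central indeterminate $y$, define a valuation on $D\otimes_LL(y)$ by
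\[
v\Bigl(\sum d_iy^i\Bigr)=\min\bigl(v(d_i)+i/e\bigr).
\]
The completion $L'$ of $L(y)$ has value group $\frac1e\mbb Z$. Its residue field is $\kappa(z)$, where $z$ is the residue of $y^e/\pi$, and this has $p$-rank $r+1$. The completion $D'=D\otimes_LL'$ is a division algebra with the same value group as $L'$. By (H1), Proposition~\ref{dichotomy} applies to $D'$. So either $\deg(D)\mid p^r$, or $\overline{D'}$ is central over $\kappa(z)$.

Assume the latter, and let $Z$ be the center of $\bar D$. Let $c\in Z$ be fixed by all $\kappa$-automorphisms of $Z$. A lift $\til c\in D$ satisfies $v(d\til c-\til cd)>v(d)$ for all $d\in D^\times$, and hence for all nonzero $d\in D[y]$. So $c$ is central in $\overline{D'}$. Thus $c\in\kappa(z)$, and so $c\in\kappa$. Since $Z/\kappa$ is normal, it is therefore separable.

Choose a maximal subfield $M$ of $\bar D$ that is separable over $\kappa$, and lift it to an unramified subfield $M_1\subset D$. The centralizer of $M_1$ has residue algebra $M$. So it is topologically generated over $M_1$ by a uniformizer, and is commutative. Hence $M_1$ is a maximal subfield and the class is tame. The last assertion follows from (H4) and (B1).
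\end{proof}

\begin{cor}\label{discrete bound}
Let $L$ be a henselian discretely valued field with residue field $\kappa$, and let $\alpha\in{}_\ell\!\Br(L)$. Then $\ind(\alpha)$ divides $\ell^{b_\ell(k)}$ in each of these cases:
\begin{enumerate}[(a)]
\item $\kappa$ is algebraic over $k$, or is a one-variable function field over $k$;
\item $\ell=p$, and $\kappa$ is a complete discretely valued field whose residue field $k'$ is finite over $k$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\alpha$ is not tame, then $\ell=p=\cha(\kappa)$ and $\kappa$ has $p$-rank at most $n+1$. So Theorem~\ref{intro dvf} and Lemma~\ref{b lemma}(c) apply. If $\alpha$ is tame, its index is $[\kappa_\chi:\kappa]\ind(\beta_{\kappa_\chi})$ as in (H4). In case (a) we conclude by Lemma~\ref{b lemma}(a) or by the definition of $b_\ell(k)$.

In case (b), suppose first that $\beta$ is tame and $\kappa_\chi/\kappa$ is unramified. Then (H4) and Lemma~\ref{b lemma}(a) give the bound. In the remaining cases we show that $\ind(\beta_{\kappa_\chi})\mid p^n$, which suffices by Lemma~\ref{b lemma}(c). If $\beta$ is not tame, this follows from Theorem~\ref{intro dvf}. So let $\beta=\til\beta_0+(\chi_1,\pi_\kappa)$. If $\kappa_\chi/\kappa$ has ramification index $p$, then $\beta_{\kappa_\chi}$ is unramified and (B1) applies. Otherwise the residue field $k''$ of $\kappa_\chi$ is inseparable of degree $p$ over $k'$. Then $\beta_0$ is split by $k'^{1/p}$, which has degree $p^{n-1}$ over $k''$. So again $\ind(\beta_{\kappa_\chi})\mid p^n$.
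\end{proof}

\subsection{Dense value groups}

Call a valuation \emph{dense} if its value group is a dense subgroup of $\mbb R$. For such valuations the inequality in (H1) can be strict. We remove this defect by coarsening the valuation on an ultrapower, an idea used by Jahnke and Kartas \cite{JK}.

Let $(L,v)$ be dense of residue characteristic $p$, with valuation ring $V$ and maximal ideal $\m$. Fix a nonprincipal ultrafilter on $\mbb N$. Limits are taken along it in $[-\infty,\infty]$, and a star denotes an ultrapower. The sequences $(a_i)$ with $\lim v(a_i)\ge0$ form a valuation ring $O$ of $L^*$. It contains $V^*$, so it is henselian if $V$ is. Let $L^\natural$ be its residue field, which has characteristic $p$.

\begin{lem}\label{truncation}
Let $J$ be an ideal of $V$ with $0\ne J\subsetneq\m$. Then $L^\natural$ is the fraction field of $(V/J)^*$ modulo its nilradical. In particular $L^\natural$ depends only on the ring $V/J$.
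\end{lem}

\begin{proof}
The field $L^\natural$ is the fraction field of the image of $V^*$, and the kernel of $V^*\to L^\natural$ is given by $\lim v(a_i)>0$. Since $0<\inf v(J)<\infty$, this condition says exactly that $(a_i)$ is nilpotent in $(V/J)^*$.
\end{proof}

We will use that if $L$ is complete and $\nu$ is a norm (written additively) on a finite-dimensional $L$-vector space, then for every $\varepsilon>0$ there is a basis $(e_j)$ with
\begin{equation}\label{almost on}
\Bigl|\nu\Bigl(\sum c_je_j\Bigr)-\min v(c_j)\Bigr|\le\varepsilon\quad\text{for all nonzero }(c_j).
\end{equation}
This follows from \cite[2.6.2, Proposition~3]{BGR} by rescaling the basis vectors.

\begin{prop}\label{dense csa}
Let $L$ be henselian and dense, of residue characteristic $p$.
\begin{enumerate}[(a)]
\item Suppose that $L^\natural$ has $p$-rank at most $m$, and that $\alpha\in{}_p\!\Br(L)$ has index greater than $p^{m-1}$. Then some class in ${}_p\!\Br(L^\natural)$ has the same index as $\alpha$. If $\cha(L)=p$, then for every $\varepsilon>0$ we can write $\alpha=\sum[a_j,c_j)$ with all $v(a_j)>-\varepsilon$.
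\item For every class in ${}_p\!\Br(L^\natural)$ there is a class in ${}_p\!\Br(L)$ of the same index.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $D$ be the division algebra of $\alpha$. For each $i$, choose a basis of $D\otimes\wh L$ satisfying \eqref{almost on} for the valuation, with $\varepsilon=1/i$. After a small perturbation we may take it in $D$. These bases define a basis of the division algebra $D^*=D\otimes L^*$. Its elements lie in the valuation ring of $D^*$ over $O$, and their residues are linearly independent over $L^\natural$. By Proposition~\ref{dichotomy}, $\alpha_{L^*}$ is the unramified lift of a class in ${}_p\!\Br(L^\natural)$, which has the same index.

If $\cha(L)=p$, write that class as a sum of symbols and lift them. This gives $\alpha_{L^*}=\sum[a_j,c_j)$ with $a_j\in O$. The identity says that a certain tensor product is a matrix algebra, which is a first-order condition. By \L o\'s's theorem it holds in almost all components, and in almost all components $v(a_j)>-\varepsilon$.

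(b) By (H2) the class lifts to a central division $L^*$-algebra of the same degree whose $p$-th tensor power is split. By \L o\'s's theorem such an algebra exists over $L$.
\end{proof}

The analog for quadratic forms is simpler. Part (a) below is well known; compare \cite{MMW}.

\begin{lem}\label{valued qf}
Let $L$ be a valued field with residue field $\kappa$.
\begin{enumerate}[(a)]
\item If $L$ is discretely valued, then $2\hat u(\kappa)\le\hat u(L)$, with equality if $L$ is complete.
\item If $L$ is dense of residue characteristic $p$, then $\hat u(L^\natural)\le\hat u(L)$, with equality if $L$ is complete.
\end{enumerate}
\end{lem}

\begin{proof}
A lift $q$ of an anisotropic form over a residue field is anisotropic, and in case (a) so is $q\perp\pi q$. This gives both inequalities, since $\hat u(L^*)=\hat u(L)$.

Let $L$ be complete and let $q$ be anisotropic over $L$, with polar form $B$. Put $\nu(x)=\frac12v(q(x))$. For independent vectors $x,y$, the polynomial $q(\lambda x+y)$ in $\lambda$ is irreducible, so its roots have equal valuation. Hence $v(B(x,y))\ge\nu(x)+\nu(y)$, and $\nu$ is a norm.

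In case (a), consider the lattices $\Lambda=\{\nu\ge0\}$ and $\Lambda'=\{\nu\ge\frac12\}$. The forms $q$ and $\pi^{-1}q$ induce anisotropic forms on $\Lambda/\Lambda'$ and $\Lambda'/\pi\Lambda$, whose dimensions add up to $\dim(q)$. In case (b), write $q$ in bases satisfying \eqref{almost on} with $\varepsilon=1/i$. The resulting sequence is a form over $O$ whose reduction to $L^\natural$ is anisotropic.
\end{proof}

\section{Valuations on two-dimensional local rings}\label{valuations}

Here we bound the index over the henselization of a field of type (i) at any valuation dominating $R$ (Theorem~\ref{valuation bound}). The difficult valuations are the dense ones. We first transfer them to characteristic $p$, and then study them there using differential forms.

\subsection{Reduction to characteristic $p$}

We use two results of Abhyankar \cite[Theorem~1 and Lemma~12]{Abh}. First, for a valuation dominating a two-dimensional Noetherian local domain, the rational rank plus the residual transcendence degree is at most two. If equality holds, the value group and the residue field extension are finitely generated. Second, the union of an infinite sequence of quadratic transforms of a two-dimensional regular local ring is a valuation ring. Every dominating valuation with algebraic residue field extension arises in this way.

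\begin{lem}\label{classification}
Let $E$ be of type {\rm(i)}, and let $v$ be a valuation of $E$ dominating $R$. Then one of the following holds:
\begin{enumerate}[(a)]
\item There is a discrete valuation $v_1$, equal to or coarser than $v$, whose residue field is algebraic over $k$, or a one-variable function field over $k$, or complete and discretely valued with residue field finite over $k$.
\item The valuation $v$ is dense, and it dominates a two-dimensional regular local ring with fraction field $E$ and residue field finite over $k$.
\end{enumerate}
\end{lem}

\begin{proof}
If the residue field of $v$ is transcendental over $k$, or if $v$ is discrete, then (a) holds with $v_1=v$. Suppose that $v$ has rank two, and let $v_1$ be its coarsening of rank one. If $v_1$ dominates $R$, its residue field is transcendental over $k$, and (a) holds. Otherwise $v_1$ is centered at a prime $\mathfrak p$ of height one. It is then discrete, with residue field finite over the fraction field of $R/\mathfrak p$, so again (a) holds. In the remaining case $v$ is dense with algebraic residue field. Its center on a resolution of singularities \cite{Lip} is a closed point, which gives (b).
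\end{proof}

The next lemma is in the spirit of Deligne's comparison of close local fields \cite{Del}.

\begin{lem}\label{transfer}
Let $A_0$ be a two-dimensional regular local ring whose residue field $k_0$ has characteristic $p$. Let $v$ be a dense valuation of its fraction field $E$, dominating $A_0$. Then there is a dense valuation of $k_0(X,Y)$, dominating $B_0=k_0[X,Y]_{(X,Y)}$, such that $k_0(X,Y)^\natural\cong E^\natural$.
\end{lem}

\begin{proof}
Let $V$ be the valuation ring of $v$. It is the union of the quadratic transforms $A_i$ of $A_0$ along $v$. Let $J$ be the ideal of $V$ generated by the maximal ideal of $A_0$. We construct successive quadratic transforms $B_i$ of $B_0$, and compatible local homomorphisms $\phi_i:B_i\to V/J$, with two properties. The rings $B_i$ and $A_i$ have the same image in $V/J$; and there are regular parameters $X_i,Y_i$ of $B_i$ and $x_i,y_i$ of $A_i$ that have the same images.

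The map $A_0\to V/J$ factors through $k_0$, so we can take for $\phi_0$ the composite $B_0\to k_0\to V/J$. Given $\phi_i$, we may assume that $z=y_i/x_i$ lies in $V$. Extend $\phi_i$ to $B_i[Y_i/X_i]=B_i[Z]/(X_iZ-Y_i)$ by $Z\mapsto z$. This ring has the same image as $A_i[z]$. Localizing the two rings at the preimages of the maximal ideal of $V/J$ gives $B_{i+1}$ and $A_{i+1}$. Modulo $X_i$ and $x_i$, the two rings are polynomial rings over the same residue field, and both preimages are generated by the minimal polynomial $f$ of the residue of $z$. Lift the coefficients of $f$ to $B_i$ and to $A_i$ so that the lifts agree in $V/J$. This gives $Y_{i+1}$ and $y_{i+1}$, and we put $X_{i+1}=X_i$ and $x_{i+1}=x_i$.

The union $V^\flat$ of the $B_i$ is a valuation ring that surjects onto $V/J$. Its maximal ideal is not principal, because that of $V/J$ is not. So its value group is neither $\mbb Z$ nor the lexicographic $\mbb Z^2$, and it is therefore dense. The kernel of $V^\flat\to V/J$ contains $X$ and is not maximal. Now apply Lemma~\ref{truncation}.
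\end{proof}

\subsection{Dense valuations in characteristic $p$}\label{char p}

In this subsection $k$ has characteristic $p$ and finite $p$-rank $n$, and $v$ is a dense valuation of $k(X,Y)$ dominating $B_0=k[X,Y]_{(X,Y)}$. Let $B_i$ be the quadratic transforms along $v$, with maximal ideals $\m_i$. Each completion $\wh B_i$ maps to the completion of $k(X,Y)$ at $v$. This map is injective, since otherwise $v$ would come from a one-dimensional Noetherian domain and be discrete. Let $L$ be the union of the fraction fields of the rings $\wh B_i$.

Given $0\ne f\in\wh B_i$, choose $f_0\in B_i$ with $f-f_0\in\m_i^N\wh B_i$, where $Nv(\m_i)>v(f)$. For large $j$ we have $\m_i^N\subset f_0\m_j$, so $f/f_0$ is a unit of $\wh B_j$. It follows that the valuation ring of $L$ is $\bigcup\wh B_i$, which is henselian. The field $L$ has $p$-rank at most $n+2$, and hence so do $L^*$ and $L^\natural$. By Lemma~\ref{truncation}, $L^\natural=k(X,Y)^\natural$.

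\begin{prop}\label{char p bound}
Every $\alpha\in{}_p\!\Br(L)$ has index dividing $p^{b_p(k)}$.
\end{prop}

The proof uses an invariant modeled on the one in Kato's theorem on making characters clean by blowing up \cite{Kat94}. We first set up the notation.

\medskip\noindent\textit{Charts.}
A \emph{chart} is a ring $A=\wh B_i$ together with regular parameters $x,y\in B_i$. We choose a coefficient field $k'$, so that $A=k'[[x,y]]$, and a $p$-basis $u_1,\dots,u_n$ of $k'$. Each chart has a \emph{successor} $(A',x',y')$, defined as follows.

If $v(y)/v(x)$ is irrational, take the next quadratic transform, with parameters $x,y/x$ or $x/y,y$, and keep $k'$ and the $u_i$. Otherwise write $v(y)/v(x)=a'/a$ in lowest terms and put $z=y^a/x^{a'}$. By the Euclidean algorithm, a later quadratic transform $B_j$ has a parameter $x'$ with the following properties. The elements $x',z$ generate the same multiplicative group as $x,y$; we have $v(x')=v(x)/a$; and $B_j/(x')$ is a localization of $k'[z^{\pm1}]$ at a maximal ideal. Take $A'=\wh B_j$, and let $y'$ be any second parameter.

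Fix an infinite sequence of successive charts. In both cases $x$ and $y$ are units times monomials in $x',y'$. Any nonzero $f\in A$ divides a power of $x$ in a later chart, because $v$ has rank one. So every element of $L^\times$ is a unit times a monomial in all sufficiently late charts. If all the ratios $v(y)/v(x)$ are rational, then $a\ge2$ infinitely often. For otherwise $v(x)$ would eventually be constant and at most $v(y)$, and so would be the least positive value of $v$.

\medskip\noindent\textit{Differential forms.}
Let $F$ be the fraction field of a chart, and write $z_1,\dots,z_{n+2}$ for its $p$-basis $u_1,\dots,u_n,x,y$. The wedge products of the $\dlog z_i$ form bases of the spaces $\Omega^q_F$ of absolute differentials. The rule $f\dlog g\mapsto[f,g)$ defines a surjection $\Omega^1_F\to{}_p\!\Br(F)$. Its kernel consists of the forms $\eta-C\eta$ with $\eta$ closed, where $C$ is the Cartier operator \cite[Theorem~9.2.4]{GS}.

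Let $w$ be the monomial valuation of $F$ with $w(x)=v(x)$ and $w(y)=v(y)$. Extend it to forms by taking the minimum over the coefficients. Each $f\in F$ is uniquely a sum $\sum_I f_I^pz^I$, with exponents $0\le I_i<p$, and $w(f)=\min w(f_I^pz^I)$. The derivations $z_i\,\partial/\partial z_i$ act diagonally on this decomposition, and $C$ replaces each coefficient $f$ of a closed $1$-form by $f_0$. Hence
\begin{equation}\label{estimates}
w(d\eta)\ge w(\eta),\qquad w(\dlog f)\ge0,\qquad w(C\eta)\ge w(\eta)/p\ \text{ for closed }\eta.
\end{equation}

A form is \emph{homogeneous of degree} $\gamma=(i,j)$ if its coefficients lie in $k'x^iy^j$. We put $w(\gamma)=w(x^iy^j)$. The operator $d$ preserves degrees, while $C$ sends a closed form of degree $\gamma$ to zero or to a form of degree $\gamma/p$. A form $\omega\in\Omega^1_{A[1/xy]}$ is a series of homogeneous components $\omega_\gamma$, only finitely many of which have $w(\gamma)<0$. Call $\omega$ \emph{reduced} if none of the nonzero components with $w(\gamma)<0$ is closed.

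We can reduce any $\omega$, without changing its class in $\Br(F)$, by repeatedly replacing such a closed component $\omega_\gamma$ by $C\omega_\gamma$. This terminates because a nonzero $\gamma$ is not infinitely divisible by $p$. If $\omega$ is reduced and $w(\omega)<0$, then $w(d\omega)=w(\omega)$.

We also write $\Omega^1_A(\log x)$ for the free $A$-module generated by $\Omega^1_A$ and $\dlog x$, and $\Omega^2_A(\log x)$ for its exterior square.

\begin{proof}[Proof of Proposition~\ref{char p bound}]
By Lemma~\ref{b lemma}(c), we may assume that $\ind(\alpha)>p^{n+1}$. Choose a form $\omega$ representing $\alpha$, and begin at a chart so late that $\omega\in\Omega^1_{A[1/xy]}$. At each chart, reduce $\omega$ and then pass the result to the successor. Let $s=-w(\omega)$, computed after reduction.

\medskip\noindent\textit{Step 1: The assertion holds if $s\le0$ at some chart.}
In that case $\alpha=\sum[f_i,z_i)$ with $v(f_i)\ge0$. Pass to a later chart in which the $f_i$ lie in $A$. There the old $z_i$ are units times monomials. The symbol $[f,g)$ is Azumaya over $A$ if $f\in A$ and $g\in A^\times$, and $\Br(A)=\Br(k')$. So by Hensel's lemma
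\[
\alpha=\beta+[c_1,x)+[c_2,y),\qquad \beta\in{}_p\!\Br(k'),\quad c_1,c_2\in k'.
\]
Let $k_1,k_2$ be the Artin--Schreier extensions of $k'$ defined by $c_1,c_2$. Then $\ind(\alpha)$ divides $[k_1k_2:k']\ind(\beta_{k_1k_2})$, and Lemma~\ref{b lemma}(a) applies.

From now on we assume that $s>0$ at every chart, and we derive a contradiction.

\medskip\noindent\textit{Step 2: The numbers $s$ tend to zero.}
Let $\varepsilon>0$. By Proposition~\ref{dense csa}(a) with $m=n+2$, the class $\alpha$ is represented by a form $\omega'=\sum a_j\dlog c_j$ with $v(a_j)>-\varepsilon$. In all sufficiently late charts we have $w(a_j)=v(a_j)$, so $w(\omega')>-\varepsilon$. Moreover $\omega$ and $\omega'$ then have the same class in $\Br(F)$. So $\omega-\omega'=\eta-C\eta$ with $\eta$ closed.

Suppose that $s>\varepsilon$. Then $w(\eta-C\eta)=-s$. By \eqref{estimates} this forces $w(\eta)\ge-s$, and so $w(C\eta)>-s$. But then $d\omega=d\omega'-dC\eta$ has $w(d\omega)>-s$, although $\omega$ is reduced. Thus $s\le\varepsilon$.

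If $v(y)/v(x)$ were irrational at some chart, the same would hold at all later ones. The homogeneous components of $\omega$ and their values would never change again, and $s$ would be constant. So all the ratios are rational.

\medskip\noindent\textit{Step 3: A decreasing invariant.}
Consider a chart and its successor. By Nakayama's lemma, $\Omega^1_{A'}$ is generated by the $du_i$, $dx'$ and $dz$. It follows that the old forms $\dlog z_i$ are a basis of $\Omega^1_{A'}(\log x')$. Put $r'=s/v(x')$, a positive integer. Then $x'^{r'}\omega\in\Omega^1_{A'}(\log x')$.

Write $d\omega=\sum f_e\,e$, where $e$ runs over the old basis forms $\dlog z_i\wedge\dlog z_j$. Call a monomial of $f_e$ \emph{initial} if its $w$-value is $-s$. Then
\begin{equation}\label{initial}
x'^{r'}d\omega\equiv\sum g_e(z)\,e \pmod{x'},
\end{equation}
where $g_e\in k'[z^{\pm1}]$ collects the initial monomials of $f_e$. Not all the $g_e$ vanish.

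So in every chart after the first, there is an integer $r>0$ such that $rv(x)$ is the previous value of $s$, and
\[
x^r\omega\in\Omega^1_A(\log x),\qquad x^rd\omega\notin x\,\Omega^2_A(\log x).
\]
Let $\mu\ge0$ be the largest integer with $x^rd\omega\in(x,y^\mu)\,\Omega^2_A(\log x)$. Reducing $\omega$ preserves these conditions and $\mu$. Indeed, it removes closed components, and it adds forms lying in $x^{-r+1}\Omega^1_A(\log x)$.

We claim that the successor has $\mu'\le\mu/a$. Put $\delta(e)=1$ if $e$ involves $\dlog y$, and $\delta(e)=0$ otherwise. Then $f_e\in x^{-r}y^{\delta(e)}A$ for all $e$. For some $e_0$, the monomial $x^{-r}y^{j_0}$ with $j_0=\mu+\delta(e_0)$ occurs in $f_{e_0}$. Hence every initial monomial $x^iy^j$ has $j\le j_0$, with equality only if $i=-r$.

If $x^{-r}y^{j_0}$ is initial, take $e=e_0$. The exponents of $y$ in the initial monomials of $f_e$ then lie in $[\delta(e),\delta(e)+\mu]$. If it is not initial, take any $e$ with $g_e\ne0$. The exponents then lie in $[0,j_0-1]\subset[0,\mu]$. In both cases $g_e$ is a power of $z$ times a nonzero polynomial of degree at most $\mu/a$. It therefore vanishes to order at most $\mu/a$ at any maximal ideal of $k'[z^{\pm1}]$. The claim follows from \eqref{initial}.

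Since $a\ge2$ infinitely often, $\mu=0$ in all sufficiently late charts. By Step~2, one of these charts has $s<rv(x)$. In that chart, the reduced form $\omega$ has no component of degree $(-r,0)$.

\medskip\noindent\textit{Step 4: Removing one symbol.}
We work in the chart just found, using successive approximation as in the formal Darboux theorem. Let $\m$ be the maximal ideal of $A$, and let $\mc N=\Omega^1_A(\log x)$. Write
\begin{equation}\label{shape}
\omega=x^{-r}\Bigl(\sum_{i=1}^{n+1}a_i\dlog z_i+h\,dy\Bigr),
\end{equation}
where $z_1,\dots,z_{n+1}$ are $u_1,\dots,u_n,x$. By Step~3, all the $a_i$ lie in $\m$. After subtracting the exact form $d(h_0x^{-r}y)$, where $h_0$ is the constant term of $h$, we may also assume that $h\in\m$.

For $g\in\m$ we have $x^rd(x^{-r}g)\equiv g_y\,dy\pmod{\m\mc N}$, where $g_y\in k'$ is the coefficient of $y$ in $g$. So $x^rd\omega\equiv\sum(a_i)_y\,dy\wedge\dlog z_i$ modulo $\m$. Since $\mu=0$, we may renumber so that $(a_1)_y\ne0$.

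Suppose more generally that $\omega$ has the shape \eqref{shape}, where the $z_i$ are units of $A[1/x]$, the forms $\dlog z_i$ and $dy$ are a basis of $\mc N$, all $a_i\in\m$, $(a_1)_y\ne0$, and $h\in\m^j$ with $j\ge1$. Put
\[
f=x^{-r}a_1,\qquad c=-h/(a_1)_y\in\m^j,\qquad z_1'=z_1(1+c).
\]
Then
\[
f\dlog z_1=f\dlog z_1'-d(fc)+c\,df+\frac{fc\,dc}{1+c}.
\]
The last term lies in $x^{-r}\m^{2j}\mc N\subset x^{-r}\m^{j+1}\mc N$. Modulo $x^{-r}\m^{j+1}\mc N$, the term $c\,df$ equals $-x^{-r}h\,dy$. Also $\dlog z_1'-\dlog z_1\in A\,dy+\m\mc N$, so replacing $z_1$ by $z_1'$ again gives a basis of $\mc N$. Thus $\omega+d(fc)$ has the same shape, with $z_1'$ in place of $z_1$, with the $a_i$ unchanged modulo $\m^2$, and with $h\in\m^{j+1}$.

After finitely many repetitions we have $v(x^{-r}hy)>0$. The term $x^{-r}h\,dy$ then represents $[x^{-r}hy,y)$, which is split over $L$ by Hensel's lemma. So $\alpha$ is a sum of $n+1$ symbols. This contradicts $\ind(\alpha)>p^{n+1}$.
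\end{proof}

\subsection{The bound at an arbitrary valuation}

\begin{thm}\label{valuation bound}
Let $E$ be of type {\rm(i)}, and let $E_v^h$ be its henselization at a valuation $v$ dominating $R$. For every prime $\ell$ and every $\alpha\in{}_\ell\!\Br(E)$, the index of $\alpha$ over $E_v^h$ divides $\ell^{b_\ell(k)}$.
\end{thm}

\begin{proof}
Suppose first that $\ell\ne p$. If the residue field of $v$ is transcendental over $k$, apply Corollary~\ref{discrete bound}(a). Otherwise adjoin the $\ell$-th roots of unity to $E_v^h$, which does not change the index. The value group has rational rank at most two, so it is generated modulo $\ell$ by the values of two elements $x,y$. By the Merkurjev--Suslin theorem, $\alpha$ is a sum of symbols of degree $\ell$. Expanding these, we obtain
\[
\alpha=\til\beta+(c_1,x)+(c_2,y)+j\,(x,y)
\]
with $c_1,c_2$ units. If $\ell\mid j$, apply Lemma~\ref{b lemma}(a). If $jj'\equiv1\pmod\ell$, then $\alpha$ is the sum of an unramified class and $j\,(c_2^{j'}x,c_1^{-j'}y)$, and Lemma~\ref{b lemma}(b) applies.

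Now let $\ell=p$. We may assume that $n<\infty$. In case (a) of Lemma~\ref{classification}, $E_v^h$ contains $E_{v_1}^h$, and Corollary~\ref{discrete bound} applies. In case (b), Lemma~\ref{transfer} gives a field $L$ as in Section~\ref{char p}, over a finite extension of $k$, with $(E_v^h)^\natural\cong L^\natural$. This last field has $p$-rank at most $n+2$. By Proposition~\ref{dense csa}, the index of $\alpha$ over $E_v^h$ either divides $p^{n+1}$ or equals the index of a class in ${}_p\!\Br(L)$. We conclude by Lemma~\ref{b lemma}(c) and Proposition~\ref{char p bound}.
\end{proof}

\section{Local-global principles and applications}\label{applications}

We now pass from valuations to the field $E$ by patching, and then prove the remaining theorems of the introduction.

\subsection{A local-global principle}

We treat the index and isotropy together. Fix either a class $\alpha\in\Br(E)$ and an integer $N$, or a nondegenerate quadratic form $q$ over $E$ of dimension at least three, where $\cha(E)\ne2$. Call an overfield of $E$ \emph{good} if over it $\ind(\alpha)$ divides $N$, respectively $q$ is isotropic. A finite product of fields is good if each factor is. Goodness passes to overfields, and it descends from a directed union to one of its members.

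We follow the notation of \cite{HHK15}. Let $\wh X$ be a normal projective $T$-curve with function field $F$ and closed fiber $X$. For a closed point $P\in X$, the ring $\wh R_P$ is the complete local ring at $P$. For a connected open set $U\subsetneq X$, the ring $\wh R_U$ is the $t$-adic completion of the ring of functions regular along $U$. For a branch $\wp$ of $X$ at $P$, the ring $\wh R_\wp$ is the completion of $(\wh R_P)_\wp$. Their fraction fields are $F_P$, $F_U$ and $F_\wp$, and we put $F_X=F$. We need the following results from \cite{HHK15}.

\begin{enumerate}[(P1)]
\item Let $W\subseteq X$ be connected and open, let $E=F_W$, and let $\mc P\subset W$ be a nonempty finite set of closed points. Suppose that $F_P$ is good for each $P\in\mc P$, and that $F_U$ is good for each connected component $U$ of $W\smallsetminus\mc P$. Then $E$ is good (Proposition~3.9, Examples~4.2 and~4.16).
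\item Blow up a regular closed point $Q$, with exceptional curve $\mbb P^1$. Let $\mc P\subset\mbb P^1$ be a finite set of closed points containing those on the proper transform of $X$, and let $U=\mbb P^1\smallsetminus\mc P$. Let $\wp$ run over the branches of $\mbb P^1$ at the points $P\in\mc P$. Then patching holds for the diamond
\[
\Bigl(F_Q\ \le\ F_U,\ \prod F_P\ \le\ \prod F_\wp\Bigr)
\]
and for its base change to any finite extension of $F_Q$ (Proposition~3.10, Lemma~2.10).
\item Let $(E'\le E_1,E_2\le E_0)$ be a diamond for which patching holds, with $E'\supseteq E$ a field and the $E_i$ finite products of fields. If $E_1$ and $E_2$ are good, then so is $E'$ (Theorems~4.15(b) and~4.1(d)). In the quadratic case one also needs $G(E_0)=G(E_1)G(E_2)$ for the split groups $G=\SO_{2m}$.
\end{enumerate}

The factorization in (P3) is proved in \cite{HHK15} for groups defined over $F$. We need it over $F_Q$, and the method of \cite[Theorems~2.5 and~3.2]{HHK09} adapts to that case.

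\begin{lem}\label{factorization}
In the situation of {\rm(P2)}, let $G$ be a rational connected linear algebraic group over $F_Q$. Then $\prod G(F_\wp)=G(F_U)\cdot\prod G(F_P)$.
\end{lem}

\begin{proof}
Let $\m$ be the maximal ideal of $\wh R_Q$. The rings $R_1=\wh R_U$, $R_2=\prod\wh R_P$ and $R_0=\prod\wh R_\wp$ are $\m$-adically complete. On the blow-up, $\m^j\mc O/\m^{j+1}\mc O=\mc O_{\mbb P^1}(j)$, which has vanishing $H^1$ for $j\ge0$. Hence
\[
\m^jR_0=\m^jR_1+\m^jR_2+\m^{j+1}R_0 .
\]
Identify a neighborhood of the identity in $G$ with a neighborhood of the origin in affine space. Multiplication becomes a rational map $f$, regular at the origin, with $f(\xi,0)=f(0,\xi)=\xi$. Expanding $f$ in a convergent power series, we find $j_0$ such that
\[
f(\xi+\xi',\zeta+\zeta')\equiv f(\xi,\zeta)+\xi'+\zeta'\pmod{\m^{j+1}R_0}
\]
whenever $j\ge j_0$, the vectors $\xi,\zeta$ have entries in $\m^{j_0}R_0$, and $\xi',\zeta'$ have entries in $\m^jR_0$. By successive approximation, every vector with entries in $\m^{j_0}R_0$ is of the form $f(\xi,\zeta)$, with $\xi$ over $R_1$ and $\zeta$ over $R_2$. This factors the elements near the identity. The general case follows because $G(F_P)$ is dense in $G(F_\wp)$, the group $G$ being rational.
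\end{proof}

For a generic point $\eta$ of $X$, let $F_\eta^\circ=\bigcup F_U$, where $U$ runs over the irreducible affine open neighborhoods of $\eta$ in $X$. Each $\wh R_U$ is henselian along the radical of $(t)$. So $\bigcup\wh R_U$ is a henselian local ring with residue field $k(\eta)$. Its maximal ideal is principal, and it is dominated by the completed local ring at $\eta$. Thus $F_\eta^\circ$ is a henselian discretely valued field whose residue field is a one-variable function field over $k$.

Part (a) below is a local analog of a theorem of Mehmeti \cite{Meh} for function fields.

\begin{prop}\label{lgp}
\begin{enumerate}[(a)]
\item Let $E$ be of type {\rm(i)}. If $E_v^h$ is good for every valuation $v$ dominating $R$, then $E$ is good.
\item Let $E$ be of type {\rm(ii)} or {\rm(iii)}. Then $E$ is good provided that its overfields of the following two kinds are good: fields of type {\rm(i)} with residue field finite over $k$, and henselian discretely valued fields whose residue field is a one-variable function field over $k$.
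\end{enumerate}
\end{prop}

\begin{proof}
(a) By \cite[Theorem~16]{Coh} and \cite[Th\'eor\`eme~7.1]{GO}, the ring $R$ is finite and generically separable over a subring $T[[x]]$, for some complete discrete valuation ring $T$. This subring is $\wh R_{Q_0}$ for a point $Q_0$ of $\mbb P^1_T$. Tensor products with $E$ will be over $F_{Q_0}$. Let $L\supseteq F_{Q_0}$ be a henselian valued field whose valuation dominates $\wh R_{Q_0}$. Each factor of $E\otimes L$ is henselian, and so contains some $E_v^h$. Thus $E\otimes L$ is good.

Let $Q$ be a closed point over $Q_0$ on an iterated blow-up, and suppose that some factor $E'$ of $E\otimes F_Q$ is not good. Blow up $Q$, and let $\eta$ be the generic point of the exceptional curve. Since $E\otimes F_\eta^\circ$ is good, so is $E\otimes F_U$ for a small enough open set $U$. Apply (P3) to the base change to $E'$ of the diamond in (P2). The factorization hypothesis follows from Lemma~\ref{factorization}, applied to the Weil restriction of $\SO_{2m}$ from $E'$ to $F_Q$, which is rational. We find a closed point $P$ on the exceptional curve such that $E\otimes F_P$ is not good.

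So if $E$ is not good, there is an infinite sequence of points $Q_i$, each on the blow-up of the previous one, such that no $E\otimes F_{Q_i}$ is good. The corresponding quadratic transforms of $\wh R_{Q_0}$ have as union a valuation ring of $F_{Q_0}$. The henselian local domain $\bigcup\wh R_{Q_i}$ dominates this ring, and so contains its henselization. By the first paragraph, $E\otimes\bigcup F_{Q_i}$ is good. Hence some $E\otimes F_{Q_i}$ is good, a contradiction.

(b) We have $E=F_W$ for a connected open set $W\subseteq X$ on some normal projective $T$-curve. In case (ii) this is \cite[Proposition~3.5(b)]{HHK15}. For each generic point $\eta$ of $W$, the field $F_\eta^\circ$ is good, and hence so is $F_U$ for some small neighborhood $U\subsetneq W$ of $\eta$. Let $\mc P$ be the complement in $W$ of the union of these sets. The fields $F_P$ for $P\in\mc P$ are of type (i), so (P1) applies.
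\end{proof}

\subsection{Applications to quadratic forms}

\begin{proof}[Proof of Theorem~\ref{main qf}]
Let $\sigma$ be the supremum in the statement. We may assume that it is finite. Lemma~\ref{valued qf}(a) gives $2\hat u(M)\le\hat u(M(z))$ for any field $M$. So $\sigma\ge4$. The same lemma shows that $2\hat u(\kappa)\le\sigma$ for each of the residue fields $\kappa$ in Lemma~\ref{classification}(a). (For $\kappa$ algebraic over $k$, note that an anisotropic form descends to a finite extension of $k$.)

Let $q$ be a nondegenerate form over $E$ with $\dim(q)>\sigma$. Its quadric is smooth. So $q$ is isotropic over a henselian overfield of rank one as soon as it is isotropic over the completion. By Lemma~\ref{valued qf}(a), $q$ is therefore isotropic over every henselian discretely valued overfield whose residue field is one of the above fields $\kappa$.

Now let $E$ be of type (i), and let $v$ be as in Lemma~\ref{classification}(b), with completion $E_v$. By Lemmas~\ref{valued qf}(b), \ref{truncation} and~\ref{transfer},
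\[
u(E_v)=\hat u(E^\natural)=\hat u\bigl(k_0(X,Y)^\natural\bigr)\le\hat u\bigl(k_0(X,Y)\bigr)\le\sigma .
\]
So $q$ is isotropic by Proposition~\ref{lgp}(a). Types (ii) and (iii) then follow from Proposition~\ref{lgp}(b), since $\sigma$ does not increase under finite extension of $k$.

Finally, each field $M$ in the statement has $\hat u(M)\le2[M:M^2]=8[k:k^2]$ by \cite[Corollary~1]{MMW}. If $k$ is $C_i$, then $M$ is $C_{i+2}$, and so $\hat u(M)\le2^{i+2}$.
\end{proof}

The bound $8[k:k^2]$ is attained for every $n$. For $k=\mbb F_2(s_1,\dots,s_n)$, repeated use of Lemma~\ref{valued qf}(a) gives $u(K(x))\ge2^{n+2}\hat u(\mbb F_2)=2^{n+3}$.

\subsection{Applications to central simple algebras}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Suppose first that $\per(\alpha)=\ell$, and take $N=\ell^b$. For type (i), the assertion follows from Theorem~\ref{valuation bound} and Proposition~\ref{lgp}(a). For types (ii) and (iii), it then follows from Corollary~\ref{discrete bound}(a) and Proposition~\ref{lgp}(b).

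If $\per(\alpha)=\ell^j$, then $\ell^{j-1}\alpha$ is split by a separable extension $E'/E$ of degree dividing $\ell^b$. The field $E'$ is of the same type as $E$, with residue field finite over $k$, and $\alpha_{E'}$ has period dividing $\ell^{j-1}$. We conclude by induction on $j$.

(b) By (a), the supremum is at most $\ell^b$. Each of the given fields has a discrete valuation with residue field $k(z)$, namely the order valuation of $R$ or the Gauss valuation. Let $M$, $\beta$ and $M'=M_\chi$ be as in the definition of $b_\ell(k)$. Write $M$ as a tower of simple finite extensions of $k(z)$, and lift their minimal polynomials to monic separable polynomials. This gives a finite separable extension $E'/E$ having a discrete valuation with residue field $M$.

By (H4), the $\ell$-torsion class $\til\beta+(\chi,\pi)$ over the henselization of $E'$ has index $[M':M]\ind(\beta_{M'})$. It descends to an $\ell$-torsion class over a finite separable extension of $E'$, and its index there is at least as large.
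\end{proof}

\begin{proof}[Proof of Corollary~\ref{main cor}]
In (a), we have $b_\ell(k)\le d+1$ for every $\ell$, so we may apply Theorem~\ref{main} to the primary components of $\alpha$. Part (b) is the case $d=0$, by Tsen's theorem. Part (c) follows from Lemma~\ref{b lemma}(c).
\end{proof}

\begin{ex}\label{examples}
Let $k_0$ be algebraically closed of characteristic $p$.
\begin{enumerate}[(a)]
\item If $k$ is a one-variable function field over $k_0$, then $d=1$ by \cite{SdJ}. So $\ind(\alpha)\mid\per(\alpha)^2$ for all $\alpha\in\Br(E)$. In mixed characteristic, the exponents at $p$ given by \cite{HHK15} and \cite{Sri} are $4$ and $3$.
\item If $k=k_0((s_1))\cdots((s_n))$, then induction on $n$, using Corollary~\ref{main cor}(a) for type (iii), shows that we may take $d=n$. So $\ind(\alpha)\mid\per(\alpha)^{n+1}$ for all $\alpha\in\Br(E)$, and $b_p(k)=n+1$.
\end{enumerate}
\end{ex}

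\begin{rem}
Two questions about these invariants are left open. If $\ell^d$ is the largest index of an $\ell$-torsion class over a one-variable function field over $k$, then $b_\ell(k)$ is $d$ or $d+1$. We do not know whether the first value ever occurs. Also, unlike Theorem~\ref{main}, Theorem~\ref{main qf} involves surfaces over $k$, and we do not know whether its bound is attained for every $k$.
\end{rem}

\end{document}
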